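\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Eis}{\mathrm{Eis}}
\renewcommand{\bar}[1]{\overline{#1}}

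\title[Degrees of typical newforms]{The degree of the Hecke field of a typical newform of even weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11F30, 11F33, 11F66}

\begin{document}

\begin{abstract}
We show that almost all newforms on $\Gamma_0(N)$ have a Hecke field of
degree at least $(\log N)^{1-o(1)}$, when the level varies and the weight
is bounded by a slowly growing function. In each fixed even weight
$k\geq 4$ and at prime level, we obtain the bound $\gg\log N/\log\log N$
for asymptotically at least a third of the newforms. The bounds previously
available for typical newforms did not exceed the order $\log\log N$. The
proof uses congruences modulo a prime factor of the level.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $N\geq 1$ be an integer, $k\geq 2$ an even integer, and $f$ a
normalized newform in $S_k(\Gamma_0(N))$. The Fourier coefficients of $f$
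generate a number field, whose degree we denote by $\deg f$. For squarefree
$N$, generalizations of Maeda's conjecture (\cite{Tsa}) suggest that a
typical newform of given weight has degree $N^{1-o(1)}$. Serre
(\cite{Ser97}) proved that the newforms of bounded degree have density zero
when $N$ tends to infinity and stays prime to a fixed prime, and Binder
(\cite{Bin}) removed the last condition. We consider here the problem of how
fast the degree of a typical newform grows.

Serre's proof rests on the equidistribution of Hecke eigenvalues, which
comes from the trace formula. It was made effective by Royer (\cite{Roy})
and by Murty and Sinha (\cite{MS}). Using several Hecke operators at once,
Sarnak and Zubrilina (\cite[Theorem 4]{SZ}) bounded the proportion of forms
of weight $2$ and fixed degree $d$ by $\exp(-c(\log N)^{\beta})$, for any
$\beta<2/(d+2)$. These methods give no information once $d$ is much larger
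than $\log\log N$. This is also the order of the lower bounds obtained for
the \emph{largest} degree by Lipnowski and Schaeffer (\cite{LS}) and by
Bettin, Perret-Gentil and Radziwi\l\l\ (\cite{BPR}).

Better bounds are known in two situations. An argument of Mazur (see
\cite[Section 2]{DJR}), developed by Billerey and Menares (\cite{BM}), uses
an Eisenstein congruence to produce one Galois orbit of degree
$\gg_k\log N$, for $N$ in a set of primes of lower density at least $3/4$.
On the other hand, the Hecke field is forced to contain a large abelian
field when $N$ is divisible by a high power of a prime (Brumer,
\cite{Bru}), and in many cases when the weight is odd
(\cite[Theorem 3]{BPR}). For squarefree level and trivial character, we know
of no earlier lower bound of order larger than $\log\log N$ that holds for a
positive proportion of the newforms.

We obtain an exponentially larger bound. At prime level it takes the
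following form (Theorem \ref{main} deals with more general levels).

\begin{theo*}
There is an absolute constant $c>0$ such that the following holds for all
large primes $N$, with absolute implied constants.
\begin{enumerate}
\item
Let $K\geq 2$ be even. Among the newforms of level $N$ and even weight at
most $K$, the proportion that satisfy
\[
\deg f>\frac{c\log N}{K\log\log N}
\]
is at least $1-2/K-O(N^{-1/3})$.
\item
Let $k\geq 4$ be even. Among the newforms of level $N$ and weight $k$, the
proportion that satisfy $\deg f>c\log N/(k\log\log N)$ is at least
$(k-2)/(2k-2)-O(N^{-1/3})$.
\end{enumerate}
\end{theo*}

The proof compares two facts about congruences modulo a prime $p$ dividing
$N$ exactly once. The first is that such congruences are abundant. The
number of newforms of level $N$ and weight at most $K$ grows quadratically
with $K$, but after a suitable twist the number of their systems of
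eigenvalues modulo $p$ grows at most linearly. We see this on the quaternion
algebra ramified at $p$ and $\infty$, by the method of Serre (\cite{Ser96})
and Khare (\cite{Kha}). The second fact is that, outside a small exceptional
set, two newforms of small degree cannot be congruent modulo a large prime.
Here we replace the norm in Mazur's argument by a determinant of Hecke
eigenvalues, and we prove that this determinant is not zero by means of a
zero density estimate of Thorner and Zaman (\cite{TZ}). It follows that,
apart from the exceptions, each congruence class contains at most one
newform of small degree.

As a consequence, if $K(x)$ tends to infinity slowly enough, then almost all
newforms of level at most $x$ and weight at most $K(x)$ have degree at least
$(\log x)^{1-o(1)}$ (Theorem \ref{almostall}). We also obtain an upper bound
for the number of Galois orbits. The method has limits: it says nothing
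about weight $2$ taken alone, it does not reach density one in a prescribed
weight, and it stays far from the expected power of $N$.

\subsection{Plan of the article}

Section \ref{degrees} contains the statement of the main theorem and its
consequences at a given level. We count systems of eigenvalues modulo $p$ in
Section \ref{quat}. Section \ref{indep} is analytic and does not depend on
Section \ref{quat}; it establishes a linear independence property of Hecke
eigenvalues at small primes. The two are combined in Section \ref{proof}. In
Section \ref{appli} we average over the level and count Galois orbits.

\subsection{Notation}
\label{notation}

The letters $p$, $q$, $\ell$ stand for prime numbers, and all weights are
even and at least $2$. We write $p\,\|\,N$ if $p$ divides $N$ exactly once.
We denote by $\mu$ the M\"obius function, by $\varphi$ Euler's function and
by $\tau$ the number of divisors.

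Let $H_k(N)$ be the set of normalized newforms in $S_k(\Gamma_0(N))$, let
$h_k(N)$ be its cardinality, and let $H_{\leq K}(N)$ be the union of the
$H_k(N)$ for $k\leq K$. For $f\in H_k(N)$ with Fourier coefficients $a_n(f)$
we set $\lambda_f(n)=a_n(f)n^{-(k-1)/2}$. The $a_n(f)$ are real algebraic
integers, and $|\lambda_f(\ell)|\leq 2$ by Deligne's theorem. We view
$\bar\Q$ as a subfield of $\C$. The group $\Gal(\bar\Q/\Q)$ acts on
$H_k(N)$, and the orbit of $f$ has $\deg f$ elements.

Let $N_0$ be the product of the factors $q^{v_q(N)}$ of $N$ for which
$v_q(N)\geq 2$. We call $N$ \emph{nearly squarefree} if $N\geq 16$ and
$N_0\leq\log\log N$. This includes all squarefree $N\geq 16$.

\section{Newforms and their degrees}
\label{degrees}

\subsection{Dimensions}

By the formula of \cite[Theorem 1]{Mar} we have, uniformly in $k$,
\begin{equation}
\label{dim}
h_k(N)=(k-1)\nu(N)+O(\sqrt N).
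\end{equation}
Here $12\nu(N)/N$ is the multiplicative function whose values at $q$, at
$q^2$ and at higher powers of $q$ are $1-q^{-1}$, $1-q^{-1}-q^{-2}$ and
$(1-q^{-1})(1-q^{-2})$. In particular $\varphi(N)\ll\nu(N)\ll N$, so that
$\sqrt N/\nu(N)\ll N^{-1/3}$. Summing over the weights gives, for even $K$,
\begin{equation}
\label{dimtotal}
|H_{\leq K}(N)|=\frac{K^2}{4}\nu(N)+O(K\sqrt N).
\end{equation}

\subsection{Residual systems}
\label{residual}

Let $p\,\|\,N$. Fix an embedding $\bar\Q\to\bar\Q_p$, and let $\p$ be the
corresponding prime of the ring of algebraic integers. A \emph{residual
system} is a family $x=(x_\ell)_{\ell\nmid N}$ of elements of $\bar\F_p$.
For $f\in H_k(N)$ and $\ell\nmid N$, the number
\[
b_\ell(f)=\ell^{1-k/2}a_\ell(f)=\ell^{1/2}\lambda_f(\ell)
\]
is $\p$-integral. We call $x(f)=(b_\ell(f)\bmod\p)_{\ell\nmid N}$ the
residual system of $f$. It records the traces of the twist of the mod $p$
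Galois representation of $f$ by the $(1-k/2)$-th power of the cyclotomic
character. We say that two newforms $f$, $g$ of level $N$, possibly of
different weights, are \emph{$\p$-congruent} if $x(f)=x(g)$.

\subsection{Degree bounds}
\label{statements}

The following is our main result. Its proof occupies Sections \ref{quat} to
\ref{proof}.

\begin{theo}
\label{main}
For every $\eps>0$ there exist $c>0$ and $N_1$ with the following property.
Let $N\geq N_1$ be nearly squarefree, let $p\,\|\,N$, and let $K\geq 2$ be
even. Then
\[
\#\Bigl\{f\in H_{\leq K}(N):\ \deg f\leq\frac{c\log p}{K\log\log N}\Bigr\}
\leq\frac{h_K(N)+h_2(N)}{2}+N^{\eps}.
\]
\end{theo}

In the corollaries and in Section \ref{appli} we take for $c$ the constant
attached to $\eps=1/2$. By \eqref{dim}, the right-hand side is then
\begin{equation}
\label{rhs}
\frac K2\,\nu(N)+O(\sqrt N).
\end{equation}

\begin{coro}
\label{proportions}
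Let $N$ be nearly squarefree and larger than an absolute constant, let
$p\,\|\,N$, and let $K\geq 2$ be even. Call a newform small if its degree is
at most $c\log p/(K\log\log N)$.
\begin{enumerate}
\item
The proportion of small forms in $H_{\leq K}(N)$ is at most
$2/K+O(N^{-1/3})$.
\item
The proportion of small forms in $H_K(N)$ is at most
$K/(2K-2)+O(N^{-1/3})$.
\item
For $0<\eta<1$, there are at most $2/\eta$ weights $k$ with $K/2<k\leq K$
for which the proportion of small forms in $H_k(N)$ exceeds $\eta$.
\end{enumerate}
\end{coro}

\begin{proof}
For (1) and (2), divide \eqref{rhs} by \eqref{dimtotal} and by \eqref{dim}
respectively. If $k>K/2$ then $k-1\geq K/2$. So if there are $t$ weights as
in (3), we have
\[
t\eta\Bigl(\frac K2\nu(N)-O(\sqrt N)\Bigr)\leq\frac K2\nu(N)+O(\sqrt N),
\]
which gives $t\eta\leq 2$ for large $N$.
\end{proof}

The theorem of the introduction is the case $N=p$ of (1) and (2).

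\begin{rema}
The weight is allowed to grow with the level. For instance, let $N$ tend to
infinity through the primes, with $K\to\infty$ and
$K=o(\log N/\log\log N)$. Then (1) shows that the forms of bounded degree
have density zero in $H_{\leq K}(N)$.
\end{rema}

\section{Quaternionic modular forms modulo $p$}
\label{quat}

In this section $p\geq 5$, and $N=pM$ for an arbitrary integer $M$ prime to
$p$.

\subsection{Spaces of modular forms}

\subsubsection{Definitions}

Let $B$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$,
and $G$ the quotient of the algebraic group $B^\times$ by its center. Put
$D=B\otimes\Q_p$, with maximal order $\O_D$ and uniformizer $\varpi_D$, and
let $U_p=\O_D^\times/\Z_p^\times\subset G(\Q_p)$. Using a maximal order of
$B$, identify $B\otimes\Q_q$ with $M_2(\Q_q)$ for $q\neq p$. For $M'\mid M$,
let $U(M')=U_pU^p(M')$, where $U^p(M')$ is the image of the group of
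elements of $\prod_{q\neq p}\GL_2(\Z_q)$ that are upper triangular modulo
$M'$.

Let $E\subset\bar\Q_p$ be the unramified quadratic extension of $\Q_p$, with
ring of integers $\O$ and residue field $\F$. If $W$ is an $\O$-module with
an action of $U_p$, let $S(W,M')$ be the module of functions
$\phi:G(\Q)\backslash G(\A_f)\to W$ such that
\[
\phi(gu)=u_p^{-1}\phi(g)\qquad(g\in G(\A_f),\ u\in U(M')).
\]
The usual double cosets define commuting operators $T_\ell$ on $S(W,M')$ for
$\ell\nmid N$, functorially in $W$.

Choose representatives $g_j$ of the finite set
$G(\Q)\backslash G(\A_f)/U(M')$. Then $S(W,M')=\bigoplus_jW^{\Gamma_j}$,
where $\Gamma_j=g_j^{-1}G(\Q)g_j\cap U(M')$. Since
$\A_f^\times=\Q^\times\widehat\Z^\times$, the group $\Gamma_j$ is isomorphic
to the unit group of an order of $B$ modulo $\pm1$. Its order therefore
divides $12$. As $p\geq 5$, the functor $W\mapsto S(W,M')$ is exact.

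\subsubsection{Multiplicities}
\label{mult}

Let $\bar W$ be a finite-dimensional continuous representation of $U_p$ over
$\F$, and $x$ a residual system. We denote by $m(\bar W,M',x)$ the dimension
of the generalized eigenspace for $x$ in $S(\bar W,M')\otimes_\F\bar\F_p$.
By exactness, it is additive in short exact sequences in $\bar W$.

Suppose that $\bar W=W/pW$, for a stable lattice $W$ in a representation $V$
of $U_p$ over $E$. Then $S(W,M')$ is a lattice in $S(V,M')$, with reduction
$S(\bar W,M')$. Hence $m(\bar W,M',x)$ is the number of systems of
eigenvalues in $S(V,M')\otimes_E\bar\Q_p$ that reduce to $x$, counted with
multiplicity.

To remove the oldforms we use the Dirichlet convolution $\beta=\mu*\mu$. The
function $\beta*\tau$ takes the value $1$ at $1$ and vanishes elsewhere, and
$\beta*1=\mu$. We set
\[
m(\bar W,x)=\sum_{M'\mid M}\beta(M/M')\,m(\bar W,M',x).
\]
This integer is again additive in $\bar W$, and it is zero for all but
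finitely many $x$.

\subsection{Two kinds of coefficients}

\subsubsection{Algebraic representations}

An isomorphism $D\otimes E\simeq M_2(E)$ makes
$V_k=\Sym^{k-2}E^2\otimes\det^{1-k/2}$ into a representation of $G(\Q_p)$.
Let $\bar V_k$ be the reduction of a $U_p$-stable lattice. Write $n_k(x)$
for the number of $f\in H_k(N)$ with $x(f)=x$. Let $x_{\Eis}$ be the residual
system $(\ell+1)_{\ell\nmid N}$, and let $e(x)$ be $1$ if $x=x_{\Eis}$ and
$0$ otherwise.

\begin{lemm}
\label{classical}
We have $m(\bar V_2,x)=n_2(x)+\mu(M)e(x)$, and $m(\bar V_k,x)=n_k(x)$ for
$k\geq 4$.
\end{lemm}

\begin{proof}
We use the correspondence of Eichler and Jacquet--Langlands (\cite{JL}; see
\cite{Gro} for the passage to $p$-adic coefficients). It says that
$S(V_k,M')\otimes_E\bar\Q_p$ is the direct sum of the following Hecke
modules. For each $M''\mid M'$ and each $f\in H_k(pM'')$, there is a summand
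of dimension $\tau(M'/M'')$. As the central character is trivial, $T_\ell$
acts on it by $\ell^{1/2}\lambda_f(\ell)$. If $k=2$ there is also the line
of constant functions, on which $T_\ell$ acts by $\ell+1$. The lemma now
follows from Paragraph \ref{mult} and the values of $\beta*\tau$ and
$\beta*1$.
\end{proof}

\subsubsection{Characters}

Identify $\O_D/\varpi_D$ with $\F$. Let $\chi:U_p\to\O^\times$ send $u$ to
the Teichm\"uller lift of $\bar u^{\,p-1}$. This character has order $p+1$.
We denote its reduction by $\bar\chi$, and we set $m_i(x)=m(\bar\chi^i,x)$.

\begin{lemm}
\label{characters}
\begin{enumerate}
\item
The semisimplification of $\bar V_k$ is $\bigoplus_{|i|<k/2}\bar\chi^i$.
\item
We have $m_{-i}(x)=m_i(x)$ for all $i$.
\item
We have $m_i(x)\geq 0$ for $1\leq i\leq(p-1)/2$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The kernel of $\O_D^\times\to\F^\times$ is a pro-$p$-group. So it is
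enough to find the eigenvalues of a root of unity in $\O_D^\times$ of order
$p^2-1$. If its eigenvalues on $E^2$ are $\zeta$ and $\zeta^p$, then its
eigenvalues on $V_k$ are the $\zeta^{(p-1)i}$ with $|i|<k/2$.

(2) The element $\varpi_D\in G(\Q_p)$ normalizes $U(M')$. It acts on $\F$ by
the Frobenius, so it transforms $\chi$ into $\chi^p=\chi^{-1}$. Right
translation by $\varpi_D$ is therefore an isomorphism from
$S(\bar\chi^i,M')$ to $S(\bar\chi^{-i},M')$, and it commutes with the
$T_\ell$.

(3) We apply Paragraph \ref{mult} to the lift $\chi^i$ of $\bar\chi^i$. This
character has finite order, so the corresponding space of forms is defined
over $\bar\Q$. Its extension to $\C$ is
\[
\bigoplus_\pi\pi_p[\chi^{-i}]\otimes(\pi^p)^{U^p(M')}.
\]
Here $\pi$ runs over the automorphic representations of $G(\A)$ that are
trivial at infinity, $\pi^p$ is the finite part of $\pi$ away from $p$, and
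$\pi_p[\chi^{-i}]$ is the subspace of $\pi_p$ on which $U_p$ acts by
$\chi^{-i}$.

A one-dimensional $\pi$ is the composite of the reduced norm with a
character of order at most $2$. It does not contribute, because $0<2i<p+1$
and so $\chi^{2i}\neq 1$. Every other $\pi$ agrees away from $p$ and
$\infty$ with a cuspidal representation of $\GL_2(\A)$. Let $M_\pi$ be the
conductor of $\pi^p$. By \cite{Cas}, the space $(\pi^p)^{U^p(M')}$ has
dimension $\tau(M'/M_\pi)$ if $M_\pi\mid M'$, and is zero otherwise. Thus
$m_i(x)$ is the sum of the $\dim\pi_p[\chi^{-i}]$ over those $\pi$ with
$M_\pi=M$ whose eigenvalues reduce to $x$.
\end{proof}

\subsection{The number of residual systems}

\begin{prop}
\label{count}
Let $K$ be even, with $2\leq K\leq p+1$. Then the elements of
$H_{\leq K}(N)$ have at most $(h_K(N)+h_2(N)+3)/2$ distinct residual
systems.
\end{prop}

\begin{proof}
This is clear for $K=2$, so let $K\geq 4$. Lemmas \ref{classical} and
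\ref{characters} give, for $4\leq k\leq K$,
\begin{equation}
\label{blocks}
n_k(x)=n_2(x)+\mu(M)e(x)+2\sum_{i=1}^{k/2-1}m_i(x),
\end{equation}
and all the $m_i(x)$ that appear are nonnegative integers. Set
$s(x)=\sum_{i=1}^{K/2-1}m_i(x)$. If $x\neq x_{\Eis}$ is the residual system
of an element of $H_{\leq K}(N)$, it follows that $n_2(x)+s(x)\geq 1$. So
the number of residual systems is at most $1+h_2(N)+\sum_xs(x)$. Summing
\eqref{blocks} over $x$ with $k=K$, we find
\[
\sum_xs(x)=\frac{h_K(N)-h_2(N)-\mu(M)}{2},
\]
and the proposition follows.
\end{proof}

\begin{rema}
The term $n_2(x)$ in \eqref{blocks} corresponds to congruences between
weight $k$ and weight $2$ through a power of the operator $\theta$; for
$k=4$ and $N=p$ these were considered by Calegari and Stein (\cite{CS}). The
factor $2$ corresponds to congruences between newforms with opposite
Atkin--Lehner signs at $p$. These were studied by Rozensztajn
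(\cite[Theorem 6.2.1]{Roz}), and the use of the action of $\varpi_D$ on the
reduction of a symmetric power to obtain them appears in that paper.
\end{rema}

\section{Independence of Hecke eigenvalues}
\label{indep}

In this section we fix $0<\eps<1$. The level $N$ is nearly squarefree and
large in terms of $\eps$, and $\cH$ is the set of newforms of level $N$ and
weight at most $\log N$. Implied constants may depend on $\eps$. The idea of
distinguishing most forms of a family by their eigenvalues at very small
primes, through large sieve or zero density estimates, goes back in this
setting to Duke and Kowalski (\cite{DK}) and to Kowalski and Michel
(\cite{KM}).

\subsection{Representations attached to pairs of newforms}

\subsubsection{Twists}
\label{twists}

Let $\pi_f$ be the unitary cuspidal representation of $\GL_2(\A)$ attached
to $f\in\cH$. It has trivial central character and is tempered at every
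place. At a prime $q\,\|\,N$ it is an unramified twist of the Steinberg
representation. Such a prime exists because $N_0<N$, so $\pi_f$ is not
dihedral.

We write $f\sim g$ if $\pi_g\simeq\pi_f\otimes\psi$ for some character
$\psi$. This character is then unique, it satisfies $\psi^2=1$, and it is
trivial only if $f=g$. At a prime $q\nmid N_0$, the components of $\pi_f$
and $\pi_g$ are both unramified or both unramified twists of the Steinberg
representation, so $\psi$ is unramified at $q$. Hence the conductor of
$\psi$ divides $2N_0$, and each class for $\sim$ has at most $2N_0$
elements.

\subsubsection{Functorial lifts}

For $f,g\in\cH$ we set
\[
\Pi_{f,g}=
\begin{cases}
\Ad(\pi_f)\otimes\psi&\text{if }\pi_g\simeq\pi_f\otimes\psi,\\
\pi_f\boxtimes\pi_g&\text{if }f\not\sim g.
\end{cases}
\]
In the first case this is a cuspidal representation of $\GL_3(\A)$, by the
theorem of Gelbart and Jacquet (\cite{GJ}). In the second case it is a
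cuspidal representation of $\GL_4(\A)$, by the theorem of Ramakrishnan
(\cite[Theorem M]{Ram}). The Rankin--Selberg function
$L(s,\pi_f\times\pi_g)$ is equal to $L(s,\psi)L(s,\Pi_{f,g})$ in the first
case and to $L(s,\Pi_{f,g})$ in the second, and likewise for gamma factors
and conductors. In particular, for $\ell\nmid N$,
\begin{equation}
\label{product}
\lambda_f(\ell)\lambda_g(\ell)=
\begin{cases}
\lambda_{\Pi_{f,g}}(\ell)+\psi(\ell)&\text{if }\pi_g\simeq\pi_f\otimes\psi,\\
\lambda_{\Pi_{f,g}}(\ell)&\text{if }f\not\sim g,
\end{cases}
\end{equation}
where $\lambda_\Pi(n)$ is the $n$-th coefficient of $L(s,\Pi)$.

The inverse roots of the Euler factors of $L(s,\Pi_{f,g})$ have absolute
value at most $1$. Its gamma factor is a product of at most four functions
$\Gamma_{\mathbb{R}}(s+\kappa)$, with integers $0\leq\kappa\leq\log N$. Its
conductor is at most $N^4$ by \cite{BH}. Hence, for large $N$, the analytic
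conductor of $\Pi_{f,g}$ is at most $N^5$.

\begin{lemm}
\label{fibres}
For a given $\Pi$, there are at most $4N_0$ forms in $\cH$ that belong to a
pair $(f,g)$ with $\Pi_{f,g}\simeq\Pi$.
\end{lemm}

\begin{proof}
By \cite[Theorem 4.1.2]{Ram}, the representation $\Ad(\pi_f)$ determines
$\pi_f$ up to twist. If $\Pi=\Ad(\pi_f)\otimes\psi$, then $\psi$ is the
central character of $\Pi$. So $\Pi$ determines the class of $f$, which is
also that of $g$.

Suppose that $\Pi=\pi_f\boxtimes\pi_g$. For $\ell\nmid N$, the exterior
square of the Satake parameter of $\Pi$ is the direct sum of the Satake
parameters of $\Ad(\pi_f)$ and $\Ad(\pi_g)$. By strong multiplicity one for
isobaric sums (\cite[Theorem 4.4]{JS}), $\Pi$ determines the set
$\{\Ad(\pi_f),\Ad(\pi_g)\}$. So $f$ and $g$ lie in a union of two classes
that depends only on $\Pi$.
\end{proof}

\subsection{Sums over primes}

\subsubsection{The exceptional set}

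For a unitary cuspidal representation $\Pi$ of $\GL_n(\A)$, let
$Z_\Pi(\sigma,T)$ be the number of zeros $\rho$ of $L(s,\Pi)$ with
$\re\rho>\sigma$ and $|\im\rho|\leq T$. We use the following unconditional
result.

\begin{theo}[{\cite[Theorem 1.2]{TZ}}]
\label{density}
For $Q,T\geq 1$ and $0\leq\sigma\leq 1$ we have
\[
\sum_\Pi Z_\Pi(\sigma,T)\ll_n(QT)^{10^7n^4(1-\sigma)}.
\]
The sum is over the cuspidal representations of $\GL_n(\A)$ of analytic
conductor at most $Q$ whose central character is unitary and trivial on
$\mathbb{R}_{>0}$.
\end{theo}

Set $\delta=10^{-11}\eps$. We call $\Pi_{f,g}$ \emph{bad} if
$Z_{\Pi_{f,g}}(1-\delta,N)>0$. By Theorem \ref{density} for $n=3,4$, with
$Q=N^5$ and $T=N$, there are $O(N^{\eps/2})$ bad representations up to
isomorphism. Let $\cE\subset\cH$ be the set of forms that belong to a pair
$(f,g)$ for which $\Pi_{f,g}$ is bad. By Lemma \ref{fibres}, we have for
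large $N$
\begin{equation}
\label{exceptional}
|\cE|\leq N^\eps.
\end{equation}

\subsubsection{Approximate orthogonality}

Fix a smooth function $w\geq 0$, supported in $[1,2]$ and of integral $1$.
Set $X=(\log N)^{3/\delta}$. We have $2N_0\leq\log X$, and $X\leq N$ for
large $N$. For $f,g\in\cH$ we define
\[
\langle f,g\rangle
=\sum_{\ell\nmid N}\lambda_f(\ell)\lambda_g(\ell)\,w(\ell/X)\log\ell.
\]

\begin{lemm}
\label{orthogonal}
Let $f,g\in\cH\setminus\cE$. Then
\[
\langle f,g\rangle=
\begin{cases}
X+O\bigl(X/(\log X)^2\bigr)&\text{if }f=g,\\
O\bigl(X/(\log X)^2\bigr)&\text{if }f\sim g\text{ and }f\neq g,\\
O\bigl(X/(\log N)^2\bigr)&\text{if }f\not\sim g.
\end{cases}
\]
\end{lemm}

\begin{proof}
Let $\Pi=\Pi_{f,g}$, and write
$-L'(s,\Pi)/L(s,\Pi)=\sum_n\Lambda(n)c(n)n^{-s}$. Then $|c(n)|\leq 4$ and
$c(\ell)=\lambda_\Pi(\ell)$. The Mellin transform
$\widehat w(s)=\int_0^\infty w(t)t^{s-1}\,dt$ is entire, and it is
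$O((1+|s|)^{-3})$ for $-1\leq\re s\leq 2$.

The function $L(s,\Pi)$ is entire. To the right of $\re s=-1/2$, its only
possible trivial zero is $s=0$, of order at most $4$. On the line
$\re s=-1/2$, the functional equation shows that its logarithmic derivative
is $O(\log N+\log(2+|s|))$. By Mellin inversion and a shift of the contour
to this line, we get
\[
\sum_n\Lambda(n)c(n)w(n/X)=-\sum_\rho\widehat w(\rho)X^\rho+O(\log N),
\]
where $\rho$ runs over the nontrivial zeros.

For real $t$, there are $O(\log N+\log(2+|t|))$ such zeros with
$|\im\rho-t|\leq 1$ (\cite[Proposition 5.7]{IK}). As $\Pi$ is not bad, the
zeros with $|\im\rho|\leq N$ contribute $O(X^{1-\delta}\log N)$. The others
contribute $O(XN^{-2}\log N)$. On the left-hand side, the higher prime
powers contribute $O(\sqrt X)$, and the primes dividing $N$ contribute
$O(\log N)$. Therefore
\[
\sum_{\ell\nmid N}\lambda_\Pi(\ell)\,w(\ell/X)\log\ell
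\ll X^{1-\delta}\log N=\frac{X}{(\log N)^2}.
\]
By \eqref{product}, this proves the lemma if $f\not\sim g$.

If $\pi_g\simeq\pi_f\otimes\psi$, we must add the sum
$\sum_{\ell\nmid N}\psi(\ell)w(\ell/X)\log\ell$. The conductor of $\psi$ is
at most $2N_0\leq\log X$. By the Siegel--Walfisz theorem and partial
summation, this sum is $X+O(X/(\log X)^2)$ if $\psi$ is trivial, and
$O(X/(\log X)^2)$ otherwise.
\end{proof}

\subsection{Linear independence}

\begin{prop}
\label{independence}
Let $A=1+3/\delta$. Let $f_1,\dots,f_r$ be distinct elements of
$\cH\setminus\cE$, with $r\leq\log N$. Then there are primes
$\ell_1,\dots,\ell_r\leq(\log N)^A$, not dividing $N$, such that
$\det(\lambda_{f_i}(\ell_j))_{i,j}\neq 0$.
\end{prop}

\begin{proof}
Consider the matrix $(\langle f_i,f_j\rangle)_{i,j}$. By Lemma
\ref{orthogonal}, its diagonal entries are at least $X/2$ for large $N$. For
a given $i$ there are at most $2N_0\leq\log X$ indices $j$ with
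$f_j\sim f_i$, so that
\[
\sum_{j\neq i}|\langle f_i,f_j\rangle|\ll\frac{X}{\log X}+\frac{X}{\log N}.
\]
For large $N$ the matrix is thus strictly diagonally dominant, hence
invertible. It follows that the $r$ vectors $(\lambda_{f_i}(\ell))_\ell$,
indexed by the primes $\ell\nmid N$ in $[X,2X]$, are linearly independent.
Finally, $2X\leq(\log N)^A$.
\end{proof}

\section{Proof of the main theorem}
\label{proof}

\subsection{Notation}

It is enough to prove Theorem \ref{main} for $0<\eps<1$. We apply Section
\ref{indep} with $\eps/2$ in place of $\eps$. This provides a constant
$A\geq 2$ depending only on $\eps$ and, for each large nearly squarefree
$N$, a set $\cE\subset\cH$ with at most $N^{\eps/2}$ elements. We say that
$f\in\cH$ is \emph{good} if none of its Galois conjugates lies in $\cE$. We
fix $p\,\|\,N$ and a prime $\p$ above it, as in Paragraph \ref{residual}.

\subsection{Congruences between forms of small degree}

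\begin{prop}
\label{repulsion}
Let $K\leq\log N$ be even. Let $f$ and $g$ be distinct good elements of
$H_{\leq K}(N)$, with $\deg f+\deg g\leq\log N$. If $f$ and $g$ are
$\p$-congruent, then
\[
\log p\leq AK(\deg f+\deg g)\log\log N.
\]
\end{prop}

\begin{proof}
Let $f_1,\dots,f_r$ be the distinct elements of the union of the Galois
orbits of $f$ and $g$, so that $r\leq\deg f+\deg g$. Let $k_i$ be the weight
of $f_i$, and put $Y=(\log N)^A$. Choose primes $\ell_1,\dots,\ell_r\leq Y$
by Proposition \ref{independence}, and consider the algebraic integers
\[
z_{ij}=\ell_j^{(K-k_i)/2}a_{\ell_j}(f_i)
=\ell_j^{K/2-1}b_{\ell_j}(f_i)
=\ell_j^{(K-1)/2}\lambda_{f_i}(\ell_j).
\]
Let $\Delta=\det(z_{ij})$.

The exponents $(K-k_i)/2$ are nonnegative integers, and they are constant on
Galois orbits. So the first expression shows that $\Gal(\bar\Q/\Q)$ permutes
the rows of the matrix, and $\Delta^2\in\Z$. The second expression shows
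that the rows indexed by $f$ and $g$ are congruent modulo $\p$. Hence
$\Delta\in\p$, and $p$ divides $\Delta^2$. The third expression shows that
$\Delta\neq 0$ and that $|z_{ij}|\leq 2Y^{(K-1)/2}$. By Hadamard's
inequality,
\[
p\leq|\Delta|^2\leq(4rY^{K-1})^r\leq Y^{Kr},
\]
since $4r\leq 4\log N\leq Y$ for large $N$. Taking logarithms gives the
result.
\end{proof}

\subsection{Counting the forms of small degree}

We can now prove Theorem \ref{main}, with $c=1/(3A)$. Set
\[
d=\frac{c\log p}{K\log\log N}.
\]
If $d<1$ there is no form to count, so assume that $d\geq 1$. Since
$\log\log N\geq 1$, we then have $K\leq\log p\leq\log N$. In particular
$p\geq 5$ and $K\leq p+1$, so Proposition \ref{count} applies. We also have
$2d\leq\log N$.

Let $f$ and $g$ be distinct good elements of $H_{\leq K}(N)$ of degree at
most $d$. If they were $\p$-congruent, Proposition \ref{repulsion} would
give
\[
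\log p\leq 2AKd\log\log N=\tfrac23\log p,
\]
which is impossible. The good forms of degree at most $d$ therefore have
pairwise distinct residual systems. By Proposition \ref{count}, there are at
most $(h_K(N)+h_2(N)+3)/2$ of them.

A form of degree at most $d$ that is not good lies in the Galois orbit of an
element of $\cE$, and this orbit has at most $d$ elements. So there are at
most $d\,|\cE|\leq N^{\eps/2}\log N$ such forms. As
$3/2+N^{\eps/2}\log N\leq N^\eps$ for large $N$, Theorem \ref{main} is
proved.
\qed

\section{Applications}
\label{appli}

\subsection{Newforms of all levels}

Most integers are nearly squarefree and have a large prime factor. This lets
us remove all conditions on the level.

\begin{theo}
\label{almostall}
Let $K=K(x)$ be an even integer that tends to infinity with $x$. Among the
newforms with trivial character, of level at most $x$ and weight at most
$K$, the proportion that satisfy
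\[
\deg f\geq\frac{\log x}{K^2\log\log x}
\]
tends to $1$ as $x\to\infty$. In particular, if $K=(\log x)^{o(1)}$, then
almost all of them have degree at least $(\log x)^{1-o(1)}$.
\end{theo}

\begin{proof}
We may assume that $K^2\leq\log x$, since otherwise the inequality holds for
every $f$. Call a level $N$ typical if $\sqrt x<N\leq x$, if $N$ is nearly
squarefree, and if $N$ has a prime factor $p\geq x^{1/\sqrt K}$.

The number of $N\leq x$ with $N_0>y$ is at most $x\sum1/n$, where the sum is
over the squarefull integers $n>y$. This sum tends to $0$ as $y\to\infty$.
The number of $N\leq x$ with no prime factor $p\geq x^{1/\sqrt K}$ is $o(x)$
by Dickman's theorem, because $K\to\infty$. Hence only $o(x)$ levels are not
typical. By \eqref{dimtotal}, each level contributes $O(K^2x)$ newforms,
while the total number of newforms is $\gg K^2x^2$. So the levels that are
not typical can be discarded.

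Let $N$ be typical, and $p$ as above. Then $p\geq\exp((\log x)^{3/4})>N_0$
for large $x$, so $p\,\|\,N$. Moreover, as soon as $K\geq c^{-2}$,
\[
\frac{c\log p}{K\log\log N}\geq\frac{c\log x}{K^{3/2}\log\log x}
\geq\frac{\log x}{K^2\log\log x}.
\]
By Corollary \ref{proportions} (1), the required inequality fails for a
proportion at most $2/K+O(x^{-1/6})$ of $H_{\leq K}(N)$. This tends to $0$
uniformly in $N$.
\end{proof}

\subsection{The number of Galois orbits}

At prime level one expects very few Galois orbits in each weight. Theorem
\ref{main} saves a power of $\log N$ over the trivial bound, on average over
the weights.

\begin{theo}
\label{orbits}
Let $N$ be a large prime and $K\geq 2$ an even integer. The number of Galois
orbits in $H_{\leq K}(N)$ is
\[
\ll\Bigl(\frac1K+\frac{K\log\log N}{\log N}\Bigr)\,|H_{\leq K}(N)|,
\]
with an absolute implied constant. In particular, if $K$ has order of
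magnitude $(\log N/\log\log N)^{1/2}$, then the average size of an orbit is
$\gg(\log N/\log\log N)^{1/2}$.
\end{theo}

\begin{proof}
Let $d=c\log N/(K\log\log N)$. There are at most $|H_{\leq K}(N)|/d$ orbits
with more than $d$ elements. The number of remaining orbits is at most the
number of forms of degree at most $d$. By \eqref{rhs} and \eqref{dimtotal},
this is $O(|H_{\leq K}(N)|/K)$.
\end{proof}

\begin{thebibliography}{Ser97}

\bibitem[BH]{BH}
C.~J. Bushnell and G.~Henniart,
\emph{An upper bound on conductors for pairs},
J. Number Theory \textbf{65} (1997).

\bibitem[Bin]{Bin}
J.~Binder,
\emph{Fields of rationality of cusp forms},
arXiv:1502.00976.

\bibitem[BM]{BM}
N.~Billerey and R.~Menares,
\emph{On the modularity of reducible mod $l$ Galois representations},
Math. Res. Lett. \textbf{23} (2016).

\bibitem[BPR]{BPR}
S.~Bettin, C.~Perret-Gentil and M.~Radziwi\l\l,
\emph{A note on the dimension of the largest simple Hecke submodule},
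arXiv:1810.02006.

\bibitem[Bru]{Bru}
A.~Brumer,
\emph{The rank of $J_0(N)$},
Ast\'erisque \textbf{228} (1995).

\bibitem[Cas]{Cas}
W.~Casselman,
\emph{On some results of Atkin and Lehner},
Math. Ann. \textbf{201} (1973).

\bibitem[CS]{CS}
F.~Calegari and W.~Stein,
\emph{Conjectures about discriminants of Hecke algebras of prime level},
Algorithmic number theory (ANTS VI), Lecture Notes in Comput. Sci.
\textbf{3076}, Springer, 2004.

\bibitem[DJR]{DJR}
L.~Dieulefait, J.~Jim\'enez Urroz and K.~Ribet,
\emph{Modular forms with large coefficient fields via congruences},
Res. Number Theory \textbf{1} (2015).

\bibitem[DK]{DK}
W.~Duke and E.~Kowalski,
\emph{A problem of Linnik for elliptic curves and mean-value estimates for
automorphic representations},
Invent. Math. \textbf{139} (2000).

\bibitem[GJ]{GJ}
S.~Gelbart and H.~Jacquet,
\emph{A relation between automorphic representations of $\GL(2)$ and
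$\GL(3)$},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978).

\bibitem[Gro]{Gro}
B.~H. Gross,
\emph{Algebraic modular forms},
Israel J. Math. \textbf{113} (1999).

\bibitem[IK]{IK}
H.~Iwaniec and E.~Kowalski,
\emph{Analytic number theory},
Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[JL]{JL}
H.~Jacquet and R.~P. Langlands,
\emph{Automorphic forms on $\GL(2)$},
Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem[JS]{JS}
H.~Jacquet and J.~Shalika,
\emph{On Euler products and the classification of automorphic forms II},
Amer. J. Math. \textbf{103} (1981).

\bibitem[Kha]{Kha}
C.~Khare,
\emph{A local analysis of congruences in the $(p,p)$ case: Part II},
Invent. Math. \textbf{143} (2001).

\bibitem[KM]{KM}
E.~Kowalski and P.~Michel,
\emph{Zeros of families of automorphic $L$-functions close to $1$},
Pacific J. Math. \textbf{207} (2002).

\bibitem[LS]{LS}
M.~Lipnowski and G.~Schaeffer,
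\emph{Detecting large simple rational Hecke modules for $\Gamma_0(N)$ via
congruences},
Int. Math. Res. Not. (2020).

\bibitem[Mar]{Mar}
G.~Martin,
\emph{Dimensions of the spaces of cusp forms and newforms on $\Gamma_0(N)$
and $\Gamma_1(N)$},
J. Number Theory \textbf{112} (2005).

\bibitem[MS]{MS}
M.~R. Murty and K.~Sinha,
\emph{Effective equidistribution of eigenvalues of Hecke operators},
J. Number Theory \textbf{129} (2009).

\bibitem[Ram]{Ram}
D.~Ramakrishnan,
\emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for
$\mathrm{SL}(2)$},
Ann. of Math. (2) \textbf{152} (2000).

\bibitem[Roy]{Roy}
E.~Royer,
\emph{Facteurs $\Q$-simples de $J_0(N)$ de grande dimension et de grand
rang},
Bull. Soc. Math. France \textbf{128} (2000).

\bibitem[Roz]{Roz}
S.~Rozensztajn,
\emph{Potentially semi-stable deformation rings for discrete series extended
types},
J. \'Ec. polytech. Math. \textbf{2} (2015).

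\bibitem[Ser96]{Ser96}
J.-P. Serre,
\emph{Two letters on quaternions and modular forms (mod $p$)},
Israel J. Math. \textbf{95} (1996).

\bibitem[Ser97]{Ser97}
J.-P. Serre,
\emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de
Hecke $T_p$},
J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem[SZ]{SZ}
P.~Sarnak and N.~Zubrilina,
\emph{Convergence to the Plancherel measure of Hecke eigenvalues},
arXiv:2201.03523.

\bibitem[Tsa]{Tsa}
P.~Tsaknias,
\emph{A possible generalization of Maeda's conjecture},
Computations with modular forms, Contrib. Math. Comput. Sci. \textbf{6},
Springer, 2014.

\bibitem[TZ]{TZ}
J.~Thorner and A.~Zaman,
\emph{An unconditional $\GL_n$ large sieve},
Adv. Math. \textbf{378} (2021); arXiv:1906.07717.

\end{thebibliography}

\end{document}
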